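\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{mainthm}{Main Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\prune}{prune}

\title{\huge Contention Resolution without Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A contention resolution scheme turns an independently sampled set into a feasible subset. It is $c$-balanced if every sampled element survives with probability at least $c$. The standard rounding theorem for submodular objectives also requires the scheme to be \emph{monotone}, and the schemes that arise from linear programming duality need not be. We ask what balance alone guarantees.

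We show that every $c$-balanced scheme, for every downward-closed constraint, rounds the multilinear extension with a ratio $\rho(c)\ge c^2/2$ that depends only on $c$. We determine this ratio asymptotically at both ends:
$\rho(c)\sim c\ln\ln(1/c)/\ln(1/c)$ as $c\to0$, and $1-\rho(1-\delta)\sim\delta\ln(1/\delta)$ as $\delta\to0$. No other rounding method does better in either regime. In particular, a constant correlation gap for linear objectives implies a constant integrality gap for all submodular objectives.

We also show that arbitrary schemes can be combined across constraints, and that the worst-case cost of making a scheme on $n$ elements monotone lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The general theory of constrained submodular maximization rests on a two-step recipe. One first finds a fractional point $x$ with a large multilinear value $F(x)=\E f(R(x))$, where $R(x)$ contains each element $i$ independently with probability $x_i$. One then samples $R(x)$ and applies a \emph{contention resolution scheme}, which discards elements until the set is feasible. Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ} proved that this retains value $c\,F(x)$ under two assumptions. The scheme must be \emph{$c$-balanced}: each sampled element survives with probability at least $c$. It must also be \emph{monotone}: enlarging the input never helps an element survive.

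Many schemes satisfy only the first assumption. The best attainable balance equals the \emph{correlation gap} of the constraint, a quantity defined through linear objectives~\cite{CVZ}. However, as Bruggmann and Zenklusen~\cite{BZ} point out, the scheme produced by this duality is not guaranteed to be monotone, so the rounding theorem does not apply to it. For bipartite matchings, Nuti and Vondr\'ak~\cite{NV} gave a non-monotone scheme that is better balanced than every monotone one.

To see what goes wrong, consider many elements with tiny probabilities that sum to $1$, and let $f(S)=1$ for every nonempty $S$. Then $F(x)\approx1-1/e$. Suppose the scheme keeps the whole sample if it has at least two elements, and otherwise keeps nothing. Its balance is about $1-1/e\approx0.63$. Its value is about $1-2/e$, which is only $0.42\,F(x)$. The scheme keeps an element precisely when that element is redundant. Raising the threshold from two makes the ratio between value and balance arbitrarily small.

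\paragraph{The general picture.}
Monotonicity enters the classical theory twice. It makes the survival of an element positively correlated with its marginal value, which gives the rounding theorem. It also makes survival under two different schemes positively correlated, which lets us intersect constraints. Without monotonicity both correlations can be negative, and it is not clear that any guarantee in terms of $c$ remains.

How much submodular value does balance alone, or equivalently the correlation gap, guarantee?

\subsection{Our Contributions}

\paragraph{Rounding with arbitrary schemes.}
Our main result answers this question, with the sharp leading constant for both small and large balance.

\begin{mainthm}[Informal; see Theorem~\ref{thm:main}]\label{main:1}
Every $c$-balanced scheme retains a $\rho(c)$ fraction of $F(x)$ for every nonnegative submodular objective, where
\begin{enumerate}
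\item $\rho(c)\ge c+(1-c)\ln(1-c)\ge c^2/2$ for all $c\in(0,1)$;
\item $\rho(c)=(1+o(1))\,c\,\dfrac{\ln\ln(1/c)}{\ln(1/c)}$ as $c\to0$;
\item $\rho(1-\delta)=1-(1+o(1))\,\delta\ln(1/\delta)$ as $\delta\to0$.
\end{enumerate}
In items 2 and 3, the upper bounds hold even for the best feasible set.
\end{mainthm}

For nondecreasing objectives the scheme is used unchanged. For general objectives its output is pruned in a random order. To our knowledge, no positive guarantee depending only on $c$ was previously known. As a consequence, submodular maximization reduces to \emph{linear} maximization, up to a constant factor, whenever the constraint has a solvable relaxation with constant correlation gap (Corollary~\ref{cor:alg}).

\paragraph{Intersections and the price of monotonicity.}
We next recover the second use of monotonicity, and then ask whether a scheme can be made monotone outright.

\begin{mainthm}[Informal; see Theorems~\ref{thm:intersect}, \ref{thm:monotonize} and~\ref{thm:separation}]\label{main:2}
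\leavevmode
\begin{enumerate}
\item Arbitrary schemes of balance $c_1$ and $c_2$ for two constraints yield a scheme of balance $\Omega\bigl(c_1c_2/\ln(e/(c_1c_2))\bigr)$ for their intersection.
\item A $c$-balanced scheme on $n$ elements yields a monotone $\Omega(c/\log n)$-balanced scheme.
\item Both logarithmic losses are necessary up to a doubly logarithmic factor. In particular, monotonicity can cost a factor $\Omega(\log n/\log\log n)$ in balance.
\end{enumerate}
\end{mainthm}

The separation in~\cite{NV} is by a constant factor. Unlike Main Theorem~\ref{main:1}, Main Theorem~\ref{main:2} is not tight: we do not close its doubly logarithmic gaps.

\subsection{Our Technique: Relabeling the Sample}\label{sec:technique}

We know nothing about a scheme except how it behaves on one product distribution. We therefore \emph{relabel} the set in front of us, one element at a time, so that the relabeled set has a product law and still resembles the original.

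Return to the example, now with threshold $r+1$. The balance is $c\approx 1/(e\,r!)$, so $r\approx\ln(1/c)/\ln\ln(1/c)$. Given that element $i$ survives, the sample contains about $r$ other elements, and $i$ appears worthless. But if we credit marginal values in a random order, then $i$ precedes all of them with probability about $1/(r+1)$, and in that case it receives full credit.

Our relabeling shows that \emph{every} survival event of probability $c$ behaves at least this well. Conditioned on the event, the sample lies inside a somewhat denser independent sample, apart from about $\ln(1/c)/\ln\ln(1/c)$ exceptional elements. In Main Theorem~\ref{main:1} the relabeling occurs only in the analysis. In Main Theorem~\ref{main:2} we run the given scheme on a relabeled input with the original law, so feasibility is inherited.

\subsection{Related Work}

\paragraph{Monotone and non-monotone schemes.}
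The rounding and combination theorems for monotone schemes, the pruning step, and the duality with the correlation gap are due to~\cite{CVZ}; the correlation gap originates in~\cite{ADSY}. For matroids, an optimal scheme can be chosen monotone~\cite{CVZ}. For bipartite matchings, the optimal monotone balance is about $0.476$~\cite{BZ}, whereas balance $0.509$ is attainable without monotonicity~\cite{NV}.

\paragraph{Online schemes and dependent rounding.}
Feldman, Svensson and Zenklusen~\cite{FSZ} prove rounding and combination theorems for \emph{greedy} online schemes. Qiu and Singla~\cite{QS} compare $\E f(S)$ with the multilinear extension when $S$ satisfies a negative dependence condition. We need neither assumption, only that $S$ is contained in an independent sample.

\paragraph{Related techniques.}
Lemma~\ref{lem:relabel} uses the sequential coupling method of Marton~\cite{Marton}, and is akin to transportation inequalities for Poisson processes~\cite{MSWW}. Lemma~\ref{lem:aging} is a form of an inequality of Birnbaum, Esary and Marshall~\cite{BEM}. Crediting marginal values at random times goes back to Owen~\cite{Owen}. Lemma~\ref{lem:reverse} is a reverse hypercontractive inequality of the kind proved by Borell~\cite{Borell} and by Mossel, Oleszkiewicz and Sen~\cite{MOS}. We prove the versions we need. Running a rule on a relabeled input with the same law is a device from Bayesian mechanism design~\cite{HL,BOT}. There it makes an agent's expected allocation monotone in her own bid; here monotonicity must hold in all the other coordinates, on every input.

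\subsection{Paper Organization}
Section~\ref{sec:model} fixes definitions, and Section~\ref{sec:overview} outlines the arguments. Main Theorem~\ref{main:1} is proved in Section~\ref{sec:rounding} and Main Theorem~\ref{main:2} in Section~\ref{sec:price}. Section~\ref{sec:conclusion} lists what remains open. Two inequalities for product measures are proved in the appendix.

\section{Our Model}\label{sec:model}

\paragraph{Notation.}
The ground set $N$ has $n$ elements. We write $A+i$ and $A-i$ for adding and removing an element, and $y_+=\max\{y,0\}$. For $x\in[0,1]^N$, the random set $R(x)$ contains each $i$ independently with probability $x_i$; we write $R$ when $x$ is clear. Elements with $x_i=0$ are discarded.

\subsection{Contention Resolution Schemes}

A \emph{constraint} is a nonempty downward-closed family $\I\subseteq2^N$, and $\conv(\I)$ is the convex hull of its indicator vectors.

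\begin{definition}
A \emph{scheme} for $\I$ is a randomized map $\pi$ with $\pi(A)\subseteq A$ and $\pi(A)\in\I$ for all $A\subseteq N$. It is \emph{$c$-balanced at $x$} if $\Pr[i\in\pi(R)\mid i\in R]\ge c$ for all $i$. It is \emph{monotone} if $\Pr[i\in\pi(A)]\ge\Pr[i\in\pi(B)]$ whenever $i\in A\subseteq B$.
\end{definition}

A \emph{relaxation} of $\I$ is a downward-closed polytope $P$ with $\conv(\I)\subseteq P\subseteq[0,1]^N$. It is \emph{solvable} if linear functions can be maximized over it in polynomial time. Its \emph{correlation gap} is
\[
\kappa=\inf_{x\in P,\ w\ge0}\ \frac{\E\max\{w(S):S\subseteq R(x),\ S\in\I\}}{\sum_iw_ix_i},
\]
where the infimum is over pairs with a positive denominator. By~\cite{CVZ}, $\kappa$ is the largest $c$ such that every $x\in P$ has a $c$-balanced scheme.

\subsection{Submodular Objectives}

A function $f:2^N\to\mathbb R_{\ge0}$ is \emph{submodular} if each marginal $f(B+i)-f(B)$ is nonincreasing in $B\subseteq N-i$. Its multilinear extension is $F(x)=\E f(R(x))$. We reserve the word ``monotone'' for schemes, and call $f$ \emph{nondecreasing} if $f(A)\le f(B)$ for $A\subseteq B$.

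To compute $\prune_f(S)$, scan $S$ in a uniformly random order and keep an element if its marginal with respect to the elements kept so far is nonnegative. If $f$ is nondecreasing, then $\prune_f(S)=S$.

\begin{definition}
For $c\in(0,1)$, let $\rho(c)$ be the infimum of $\E f(\prune_f(\pi(R)))/F(x)$ over all constraints $\I$, points $x$, schemes $\pi$ that are $c$-balanced at $x$, and submodular $f\ge0$ with $F(x)>0$. Let $\bar\rho(c)$ be the infimum of $\max_{S\in\I}f(S)/F(x)$ over those instances in which, moreover, $x\in\conv(\I)$ and $f$ is a coverage function.
\end{definition}

Clearly $\rho(c)\le\bar\rho(c)$, and both are nondecreasing in $c$. A lower bound on $\rho$ is a guarantee for every scheme. An upper bound on $\bar\rho$ limits every rounding method.

\section{Technical Overview}\label{sec:overview}

\subsection{Rounding}

Give every element an independent uniform time in $[0,1]$, and let $R_t$ be the part of the sample that arrives before time $t$. The marginal value of an element $i$ with respect to $R_t$ decreases with $t$. Fix a level, and let $\tau$ be the time at which this marginal falls to the level. Summing over levels, the contribution of $i$ to $F(x)$ is governed by $\E\tau$. Its contribution to the output is governed by $\E[\tau\ind_E]$, where $E$ is the event that $i$ survives. We must show that an event of probability $c$ cannot shorten $\tau$ by much.

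We first show that $\tau$ is rarely far below its mean: $\Pr[\tau<s]\le s/\E\tau$. This already gives a ratio of order $c^2$, and a sharper form gives the right answer near $c=1$. For small $c$ it is wasteful, because it allows $E$ to depend on the times, which the scheme never sees.

The relabeling removes this waste. With $L=\ln(1/c)$, conditioning on $E$ amounts at worst to speeding up arrivals by a factor $\Lambda$ and adding $L/\ln\Lambda$ exceptional elements. We take $\Lambda$ slightly below $L/\ln L$. The speed-up is then negligible, and the first exceptional element arrives at a time of about $(\ln L)/L$.

\subsection{Intersections and Monotone Schemes}

Here we keep each coordinate of the input with a small probability $t$ and resample the others. This preserves the law of the sample and costs a factor $t$ in balance. In return, events of probability at least $e^{-O(1/t)}$, one before and one after resampling, are negatively correlated by at most a constant factor. Two schemes run on two relabelings of the same input therefore behave almost independently.

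For $t$ of order $1/\log n$, the same inequality shows that on a typical input \emph{all} elements survive with probability $\Omega(tc)$. We lower these probabilities to a common value, and extend the scheme to subsets of typical inputs. The result is monotone.

\section{Rounding with Arbitrary Schemes}\label{sec:rounding}

Throughout this section, $h(c)=c+(1-c)\ln(1-c)$ and $L=\ln(1/c)$. Since $h(0)=0$ and $h'(c)=-\ln(1-c)\ge c$, we have $h(c)\ge c^2/2$.

\begin{theorem}\label{thm:main}
For every $c\in(0,1)$,
\[
h(c)\le\rho(c)\le\bar\rho(c)\le h(c)/c .
\]
As $c\to0$, both $\rho(c)$ and $\bar\rho(c)$ equal $(1+o(1))\,c\,(\ln L)/L$.
\end{theorem}

For $c=1-\delta$, the first statement places $1-\rho(c)$ and $1-\bar\rho(c)$ between $\delta\ln(1/\delta)/(1-\delta)$ and $\delta+\delta\ln(1/\delta)$. This gives item 3 of Main Theorem~\ref{main:1}.

We first prove the relabeling lemma, then use it to bound exit times, then construct the matching instances, and finally prove the theorem.

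\subsection{Sequential Relabeling}

\begin{lemma}\label{lem:relabel}
Let $\mu$ be the law of $R(x)$, let $\nu$ be a distribution on $2^N$ with $\KL(\nu\|\mu)<\infty$, and let $\Lambda>1$. There is a coupling of $Q\sim\nu$ and $Q'\sim R(x')$, where $x'_j=\min\{1,\Lambda x_j\}$, such that
\[
\E|Q\setminus Q'|\le\frac{\KL(\nu\|\mu)}{\ln\Lambda}.
\]
\end{lemma}

\begin{proof}
Number the elements $1,\dots,n$, and let $V_1,\dots,V_n$ be independent and uniform on $[0,1]$. After the first $j-1$ elements of $Q$ have been decided, let $q_j$ be the conditional probability under $\nu$ that $j$ is present. Put $j$ in $Q$ if $V_j<q_j$, and in $Q'$ if $V_j<\Lambda x_j$. The two sets have the required laws, and
\[
\E|Q\setminus Q'|=\sum_j\E(q_j-\Lambda x_j)_+ .
\]

Let $\phi_j(q)=q\ln(q/x_j)-q+x_j$ for $q\ge0$. We have $(1-q)\ln\frac{1-q}{1-x_j}\ge x_j-q$ for $q\in[0,1]$, so the chain rule for relative entropy gives $\KL(\nu\|\mu)\ge\sum_j\E\phi_j(q_j)$. The function $\phi_j$ is convex and nonnegative, with derivative $\ln\Lambda$ at $\Lambda x_j$. Hence $\phi_j(q)\ge(q-\Lambda x_j)_+\ln\Lambda$, and the claim follows.
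\end{proof}

\subsection{Exit Times}\label{sec:exit}

Let $(U_j)_{j\in N}$ be independent uniform times in $[0,1]$, independent of everything else. For a set $A$, write $A_t=\{j\in A:U_j<t\}$. Thus $R_t$ has the law of $R(tx)$. Fix a nonempty downward-closed family $\D$, and define
\[
\tau=\int_0^1\ind[R_t\in\D]\,dt,\qquad
G(t)=\Pr[R_t\in\D],\qquad
\bar\tau=\E\tau=\int_0^1G(t)\,dt .
\]
The function $G$ is continuous and nonincreasing with $G(0)=1$, so $0<\bar\tau\le1$. The following lemma is proved in Appendix~\ref{app:aging}.

\begin{lemma}\label{lem:aging}
For $0<s\le t\le1$, we have $G(s)\ge G(t)^{s/t}$ and $1-G(s)\le s/\bar\tau$.
\end{lemma}

The next proposition is the core of the proof.

\begin{proposition}\label{prop:exit}
Let $E$ be an event with $\Pr[E]\ge c$, such that the pair $(R,\ind_E)$ is independent of the times. Then
\begin{enumerate}
\item $\E[\tau\ind_E]\ge h(c)\,\bar\tau$;
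\item $\E[\tau\ind_E]\ge(1-o(1))\,c\,\frac{\ln L}{L}\,\bar\tau$ as $c\to0$, where the $o(1)$ term depends only on $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Item 1.}
Let $\delta=1-c$ and $a=\ln(1/\delta)$. Let $t_0>0$ be the largest $t\le1$ with $G(t)\ge\delta$, and put $W=\int_0^{t_0}G(t)\,dt$. Since $\Pr[R_t\in\D\text{ and }E]\ge G(t)-\delta$,
\[
\E[\tau\ind_E]\ge W-\delta t_0\ge0 .
\]
By Lemma~\ref{lem:aging}, $G(t)\ge\delta^{t/t_0}$ for $t\le t_0$, so $W\ge t_0(1-\delta)/a$. If $t_0<1$, then $G(t_0)=\delta$, and the same lemma gives $G(t)\le\delta^{t/t_0}$ for $t\ge t_0$. Whether or not $t_0<1$, it follows that $\bar\tau\le W+\delta t_0/a$. Therefore
\[
\frac{\E[\tau\ind_E]}{\bar\tau}\ge\frac{W-\delta t_0}{W+\delta t_0/a}\ge1-\delta-\delta a=h(c),
\]
where the second inequality holds because the middle expression increases with $W$.

\medskip\noindent\textbf{Item 2.}
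Let $c$ be small, and set
\[
\Lambda=\frac{L}{(\ln L)^4},\qquad \ell=\frac{L}{\ln\Lambda},\qquad T=\frac{(\ln L)^2}{L}.
\]
Then $\Lambda>1$ and $\Lambda T\le1$. The law $\nu$ of $R$ given $E$ has density at most $1/c$ with respect to the law $\mu$ of $R$, so $\KL(\nu\|\mu)\le L$. Take $(Q,Q')$ from Lemma~\ref{lem:relabel}, independently of the times, and let $X=Q\setminus Q'$. Thus $\E|X|\le\ell$.

Fix $0<t\le T$. If $X_t=\emptyset$ and $Q'_t\in\D$, then $Q_t\subseteq Q'_t$, and so $Q_t\in\D$. By Jensen's inequality,
\[
\Pr[X_t=\emptyset]=\E(1-t)^{|X|}\ge(1-t)^\ell .
\]
The set $Q'_t$ contains each $j$ independently with probability at most $\Lambda tx_j$. By Lemma~\ref{lem:aging},
\[
\Pr[Q'_t\notin\D]\le1-G(\Lambda t)\le\Lambda t/\bar\tau .
\]
Conditioning on $E$ leaves the times uniform and independent of $R$. Hence
\[
\Pr[R_t\in\D\mid E]=\Pr[Q_t\in\D]\ge(1-t)^\ell-\Lambda t/\bar\tau .
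\]
Integrate over $t\in[0,\bar\tau T]$, substitute $t=\bar\tau s$, and use $\bar\tau\le1$:
\[
\frac{\E[\tau\mid E]}{\bar\tau}\ge\int_0^T\bigl((1-s)^\ell-\Lambda s\bigr)\,ds
=\frac{1-(1-T)^{\ell+1}}{\ell+1}-\frac1{2L}.
\]
As $c\to0$, we have $\ell=(1+o(1))L/\ln L$ and $T\ell\to\infty$. The right-hand side is therefore $(1-o(1))(\ln L)/L$. Multiplying by $\Pr[E]\ge c$ completes the proof.
\end{proof}

\subsection{Matching Instances}

We now repeat the example of Section~\ref{sec:technique} in many blocks, and choose the constraint so that no feasible set is substantially better than the output of the threshold scheme.

\begin{lemma}\label{lem:poisson}
Let $Z$ be Poisson with mean $\lambda>0$, let $r\ge1$ be an integer, and let $c=\Pr[Z\ge r]$. Then
\[
\bar\rho(c)\le\frac{\Pr[Z\ge r+1]}{1-e^{-\lambda}} .
\]
\end{lemma}

\begin{proof}
It suffices to prove the bound for every $c<\Pr[Z\ge r]$; the stated case then follows by using a mean $\lambda'>\lambda$ and letting $\lambda'\downarrow\lambda$.

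Let $\beta=\Pr[Z\ge r+1]$ and $0<\varepsilon<1-\beta$. Take $M$ disjoint blocks of $s$ elements each, and set $x_i=\lambda/s$ for all $i$. Let $f(S)$ be the number of blocks that $S$ meets, a coverage function. Put
\[
k=\lceil(\beta+\varepsilon)M\rceil,\qquad \I=\{S:f(S)\le k\}.
\]
The union of $k$ uniformly random blocks contains each element with probability $k/M$. Hence $x\in\conv(\I)$ once $\lambda/s\le\beta$.

Call a block \emph{full} if it contains at least $r+1$ input elements. If at most $k$ blocks are full, the scheme returns all input elements in full blocks. Otherwise it returns $\emptyset$. Given $i\in R$, the block of $i$ is full with probability $\Pr[\Bin(s-1,\lambda/s)\ge r]$. Fix $s$ so large that this exceeds $c$, and that a block is full with unconditional probability at most $\beta+\varepsilon/2$. The other blocks are independent of the block of $i$, and with probability tending to $1$ as $M\to\infty$, at most $k-1$ of them are full. So the scheme is $c$-balanced for large $M$.

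Finally, $F(x)=M(1-(1-\lambda/s)^s)\ge M(1-e^{-\lambda})$, while every feasible set has value at most $k$. Let $M\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Proof of the Rounding Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Lower bounds.}
Let $\gamma\in[0,1]$ be either of the two factors multiplying $\bar\tau$ in Proposition~\ref{prop:exit}. Let $S=\pi(R)$, and let $K=\prune_f(S)$, where $S$ is scanned in the order of the times $U_j$. For $B\subseteq N-i$, define
\[
g_i(B)=\bigl(f(B+i)-f(B)\bigr)_+ .
\]
By submodularity, $g_i$ is nonincreasing. Adding the elements of $R$ in order of time gives
\begin{equation}\label{eq:upper}
f(R)\le f(\emptyset)+\sum_{i\in R}g_i(R_{U_i}).
\end{equation}
When pruning examines $i\in S$, the set kept so far is $K_{U_i}\subseteq R_{U_i}$, and its value increases by exactly $g_i(K_{U_i})\ge g_i(R_{U_i})$. Hence
\begin{equation}\label{eq:lower}
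f(K)\ge f(\emptyset)+\sum_{i\in S}g_i(R_{U_i}).
\end{equation}

Fix $i$ and condition on $i\in R$. Then $R-i$ is an independent sample on $N-i$, and the event $E=\{i\in S\}$ has probability at least $c$. The pair $(R-i,\ind_E)$ is independent of the times. For $y\ge0$, the family $\D_y=\{B\subseteq N-i:g_i(B)>y\}$ is downward-closed. Let $\tau_y$ be its exit time as in Section~\ref{sec:exit}, with $\tau_y=0$ if $\D_y$ is empty. We have $g_i(B)=\int_0^\infty\ind[B\in\D_y]\,dy$. Averaging over $U_i$ and applying Proposition~\ref{prop:exit} gives
\[
\E\bigl[\ind_E\,g_i(R_{U_i})\bigr]=\int_0^\infty\E[\tau_y\ind_E]\,dy
\ge\gamma\int_0^\infty\E\tau_y\,dy=\gamma\,\E\bigl[g_i(R_{U_i})\bigr].
\]
Multiply by $x_i$ and sum over $i$. By~\eqref{eq:upper}, \eqref{eq:lower} and $f(\emptyset)\ge0$,
\[
\E f(K)\ge f(\emptyset)+\gamma\bigl(F(x)-f(\emptyset)\bigr)\ge\gamma F(x).
\]

\medskip\noindent\textbf{Upper bounds.}
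Apply Lemma~\ref{lem:poisson} with $r=1$ and $1-e^{-\lambda}=c$. Then $\Pr[Z\ge2]=h(c)$, so $\bar\rho(c)\le h(c)/c$.

For $c\to0$, fix $\eta\in(0,1)$, let $r=\lfloor(1-\eta)L/\ln L\rfloor$, and choose $\lambda$ so that $\Pr[Z\ge r]=c$. A Poisson variable with any fixed mean $\lambda_0>0$ equals $r$ with probability at least
\[
e^{-\lambda_0}(\lambda_0/r)^r=e^{-(1-\eta+o(1))L},
\]
which eventually exceeds $c$. Hence $\lambda\to0$. Comparing the Poisson probabilities term by term gives $\Pr[Z\ge r+1]\le\frac{\lambda}{r+1}\Pr[Z\ge r]$. By Lemma~\ref{lem:poisson},
\[
\bar\rho(c)\le\frac{c}{r+1}\cdot\frac{\lambda}{1-e^{-\lambda}}
=\frac{1+o(1)}{1-\eta}\cdot\frac{c\ln L}{L}.
\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{From Linear to Submodular Objectives}

The lower bounds used only that $S\subseteq R$ and $\Pr[i\in S\mid i\in R]\ge c$. When $f$ is nondecreasing, the times appear only in the analysis. For such objectives the theorem therefore also applies to every online scheme with this selection guarantee, greedy or not. It also gives the following reduction.

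\begin{corollary}\label{cor:alg}
Let $P$ be a relaxation of $\I$ with correlation gap at least $\kappa\in(0,1)$.
\begin{enumerate}
\item For every submodular $f\ge0$, we have $\max_{S\in\I}f(S)\ge\rho(\kappa)\max_{x\in P}F(x)$.
\item Suppose that $P$ is solvable and that maximizing a nonnegative linear function over $\I$ has a polynomial-time $\alpha$-approximation. Then for every fixed $\varepsilon\in(0,\alpha\kappa)$, maximizing a nondecreasing submodular $f\ge0$ over $\I$, given a value oracle, has a randomized polynomial-time $(1-1/e-\varepsilon)\,\rho(\alpha\kappa-\varepsilon)$-approximation.
\end{enumerate}
\end{corollary}

\begin{proof}
Item 1 holds because every $x\in P$ has a $\kappa$-balanced scheme.

For item 2, let $\eta=\varepsilon/3$. The continuous greedy algorithm~\cite{CCPV} finds $x\in P$ with $\E F(x)\ge(1-1/e-\eta)\max_{S\in\I}f(S)$. We build a scheme at $x$ by the standard algorithmic form of the duality in~\cite{CVZ}. For a probability vector $p$ on $N$, let $\pi_p(A)$ be the result of running the linear algorithm with weights $p_i/x_i$ on $A$ and $0$ elsewhere, and intersecting its output with $A$. Write $b_i(p)=\Pr[i\in\pi_p(R)\mid i\in R]$. The expected weight of $\pi_p(R)$ is $\sum_ip_ib_i(p)$, which is at least $\alpha\kappa$ by the definition of the correlation gap.

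Over $H$ rounds with losses in $[0,1]^N$, the exponential weights algorithm has average regret at most $\sqrt{(\ln n)/(2H)}$~\cite[Theorem~2.2]{CL}. Choose $H$ so that this is at most $\eta$. When the algorithm plays $p$, give it sample estimates of the numbers $b_i(p)$ as losses. With polynomially many samples, all estimates are accurate to within $\eta$ with probability at least $1-\eta$. In that case the average of $b_i(p)$ over the rounds is at least $\alpha\kappa-3\eta$ for every $i$. The uniform mixture of the schemes $\pi_p$ is then $(\alpha\kappa-\varepsilon)$-balanced, and we round $x$ with it.
\end{proof}

\section{Intersections and the Price of Monotonicity}\label{sec:price}

\subsection{Measure-Preserving Relabeling}

Let $J\subseteq N$ contain each element independently with probability $t$, and let $R'$ be a fresh copy of $R(x)$. The \emph{$t$-relabeling} of a set $A$ is
\[
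\widetilde A=(A\cap J)\cup(R'\setminus J).
\]
The set $\widetilde R$ has the same law as $R$. For any scheme $\pi$, the set $J\cap\pi(\widetilde A)$ is a feasible subset of $A$. The following inequality is proved in Appendix~\ref{app:reverse}.

\begin{lemma}\label{lem:reverse}
For $0<t\le1/14$ and $u,v:2^N\to[0,1]$,
\[
\E\bigl[u(R)\,v(\widetilde R)\bigr]\ge\bigl(\E u(R)\cdot\E v(R)\bigr)^{1+14t}.
\]
\end{lemma}

We apply it on $N-i$ to the \emph{survival function} $a_i(B)=\Pr[i\in\pi(B+i)]$ of a scheme $\pi$. If $\pi$ is $c$-balanced, then $\E a_i(R-i)\ge c$.

\begin{theorem}\label{thm:intersect}
Suppose $\I_1$ and $\I_2$ have schemes that are $c_1$-balanced and $c_2$-balanced at $x$, with $c_1,c_2>0$. Then $\I_1\cap\I_2$ has a scheme whose balance at $x$ is at least
\[
\frac{c_1c_2}{39\ln\bigl(e/(c_1c_2)\bigr)} .
\]
It calls each of the two given schemes once.
\end{theorem}

\begin{proof}
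Let $\pi_1,\pi_2$ be the schemes, and let $t=1/\bigl(14\ln(e/(c_1c_2))\bigr)$. On input $A$, form two $t$-relabelings $\widetilde A_1,\widetilde A_2$ with the same $J$ and independent fresh samples. Return $J\cap\pi_1(\widetilde A_1)\cap\pi_2(\widetilde A_2)$, running the schemes with independent randomness. This is a subset of $A$ that lies in both families.

Condition on $i\in R\cap J$. Both relabeled sets then contain $i$. On $N-i$, they are samples of $R(x)$ that agree on $J$ and are independent elsewhere, so they have the joint law of $(R,\widetilde R)$. By Lemma~\ref{lem:reverse}, applied to the two survival functions, $i$ is returned with probability at least $(c_1c_2)^{1+14t}\ge c_1c_2/e$. The balance is therefore at least $tc_1c_2/e$, and $14e<39$.
\end{proof}

All relabeling choices can be made in advance, so the same construction combines online schemes for a fixed arrival order.

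\subsection{Making a Scheme Monotone}

\begin{theorem}\label{thm:monotonize}
Let $n\ge2$. If $\I$ has a scheme that is $c$-balanced at $x$, with $c>0$, then it has a monotone scheme whose balance at $x$ is at least $c/(153\ln(2n^3))$.
\end{theorem}

\begin{proof}
Since $c>0$, all singletons are feasible. Choosing a uniformly random $i\in N$ and returning $A\cap\{i\}$ is monotone and $1/n$-balanced, so we may assume $c>1/n$. Let $\pi$ be the given scheme and $t=1/(14\ln(2n^3))$. Define $\pi'(A)=J\cap\pi(\widetilde A)$. For $i\in A$,
\[
\Pr[i\in\pi'(A)]=t\,y_i(A-i),\qquad\text{where } y_i(B)=\E a_i(\widetilde B)
\]
and the last relabeling is on $N-i$.

\paragraph{Most inputs are good for all their elements.}
Let $\varphi=\Pr[y_i(R-i)<c/e]$, and suppose $\varphi\ge1/(2n^2)$. Then $\varphi c\ge1/(2n^3)$. Lemma~\ref{lem:reverse}, with $u=\ind[y_i<c/e]$ and $v=a_i$, gives
\[
\frac{\varphi c}{e}>\E\bigl[u(R-i)\,y_i(R-i)\bigr]\ge(\varphi c)^{1+14t}\ge\frac{\varphi c}{e},
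\]
a contradiction. Call $A$ \emph{good} if $y_i(A-i)\ge c/e$ for all $i\in A$. By a union bound, $R$ fails to be good with probability at most $1/(2n)$.

\paragraph{Elements with $x_i\ge1/n$.}
Define a scheme $\sigma$ as follows. If $A$ has no good superset, return $\emptyset$. Otherwise fix a good superset $B$, compute $A\cap\pi'(B)$, and keep each of its elements $i$ with probability $c/(e\,y_i(B-i))$. For $i\in A$,
\[
\Pr[i\in\sigma(A)]=\frac{tc}{e}\cdot\ind[A\text{ has a good superset}],
\]
so $\sigma$ is monotone. If $x_i\ge1/n$, then $R$ is good with probability at least $1/2$ given $i\in R$. Such an element survives with conditional probability at least $tc/(2e)$.

\paragraph{Elements with $x_i<1/n$.}
Let $\sigma'$ return a uniformly random input element among those with $x_i<1/n$, if there is one. This scheme is monotone. Each such element has fewer than one competitor in expectation, so by Jensen's inequality it survives with conditional probability at least $1/2$.

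The equal mixture of $\sigma$ and $\sigma'$ is monotone and has balance at least $tc/(4e)$. Since $56e<153$, this proves the theorem.
\end{proof}

Theorem~\ref{thm:monotonize} is an existence statement; we do not claim that a good superset can be found efficiently.

\subsection{An Unbounded Separation}

A single family shows that the losses in Theorems~\ref{thm:intersect} and~\ref{thm:monotonize} are nearly optimal. Take $m\ge2$ disjoint blocks of $m$ elements each, so $n=m^2$, and let $\I_m$ consist of the sets contained in one block. Let $r$ be the largest integer with $r^{r+1}\le m$. Then $r=\Theta(\log n/\log\log n)$.

\begin{theorem}\label{thm:separation}
Every $x\in\conv(\I_m)$ has an $r/(8m)$-balanced scheme. At the point $x\equiv1/m$ of $\conv(\I_m)$:
\begin{enumerate}
\item some coverage function has $\max_{S\in\I_m}f(S)\le(1.6/m)\,F(x)$;
\item every monotone scheme has balance at most $1.6/m$;
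\item some partition matroid $\I'$ has a $(1-1/e)$-balanced scheme, but every scheme for $\I_m\cap\I'$ has balance at most $1/m$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{The scheme.}
Fix $x\in\conv(\I_m)$. For a block $b$, let $z_b=\max\{1/m,\max_{i\in b}x_i\}$. By convexity, $\sum_b\max_{i\in b}x_i\le1$, so $\sum_bz_b\le2$. We claim that
\begin{equation}\label{eq:bin}
\Pr[\Bin(m,z_b)\ge r]\ge z_b/4 .
\end{equation}
If $z_b\le r/m$, the left-hand side is at least
\[
\Pr[\Bin(m,1/m)=r]\ge\binom mr m^{-r}e^{-1}\ge\frac{r^{-r}}{e}\ge\frac{r}{4m}.
\]
If $z_b\ge r/m$, it is at least $\Pr[\Bin(m,r/m)\ge r]\ge1/2$, because an integer mean of a binomial distribution is a median~\cite{KB}.

The scheme first pads its input with independent dummy elements, so that each of the $m$ elements of block $b$ is present with probability exactly $z_b$. If block $b$ has at least $r$ present elements, the scheme \emph{flags} it with an independent coin. By~\eqref{eq:bin}, the coin can be biased so that $b$ is flagged with overall probability $z_b/4$. If exactly one block is flagged, the scheme returns the real input elements of that block. Otherwise it returns $\emptyset$.

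Let $i\in b$, and let $Y$ be the number of present elements of $b$. The padded set has the same law given $i\in R$ as given that $i$ is present. By symmetry within the padded block,
\[
\Pr[b\text{ is flagged}\mid i\in R]=\frac{\E\bigl[Y\,\ind[b\text{ is flagged}]\bigr]}{mz_b}\ge\frac{r}{4m}.
\]
Independently, no other block is flagged with probability at least $1-\sum_{b'}z_{b'}/4\ge1/2$. The balance is thus at least $r/(8m)$.

\medskip\noindent\textbf{The upper bounds.}
Let $x\equiv1/m$, and let $f$ count the blocks that a set meets. Feasible sets have value at most $1$, and $F(x)\ge(1-1/e)m$. This gives item 1. A monotone $c$-balanced scheme satisfies $\E f(\pi(R))\ge c\,F(x)$ for every nondecreasing submodular $f\ge0$~\cite{CVZ}, so item 2 follows.

For item 3, let $\I'$ allow at most one element from each block. Keeping a uniformly random input element of each nonempty block has balance $1-(1-1/m)^m\ge1-1/e$. The sets in $\I_m\cap\I'$ have at most one element, while $\E|R|=m$. So no scheme for the intersection has balance above $1/m$.
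\end{proof}

Since the scheme works at every point of $\conv(\I_m)$, item 1 also shows that the dependence on $\kappa$ in the first part of Corollary~\ref{cor:alg} is optimal up to a constant factor.

\section{Conclusion and Future Research Directions}\label{sec:conclusion}

Balance alone suffices for submodular rounding. Dropping monotonicity costs a constant factor when the balance is constant, and a factor $(1+o(1))\ln(1/c)/\ln\ln(1/c)$ when it is small.

Several questions remain. We do not know $\rho(c)$ exactly for fixed $c$; the instances of Lemma~\ref{lem:poisson} are natural candidates for the worst case. The bounds of Section~\ref{sec:price} leave doubly logarithmic gaps. Finally, the separation in Theorem~\ref{thm:separation} uses a balance that tends to zero. Does a scheme of constant balance always imply a \emph{monotone} scheme of constant balance?

\appendix

\section{Deferred Proofs}

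\subsection{Proof of Lemma~\ref{lem:aging}}\label{app:aging}

We show that for $\theta\in(0,1]$, $y\in[0,1]^N$ and nonincreasing $g:2^N\to\mathbb R_{\ge0}$,
\begin{equation}\label{eq:power}
\E\bigl[g(R(\theta y))^\theta\bigr]\ge\bigl(\E g(R(y))\bigr)^\theta .
\end{equation}
For one element, the case $g\equiv0$ is trivial. Otherwise, scale $g$ so that it equals $1$ when the element is absent and $b\in[0,1]$ when it is present. Then
\[
1-\theta y(1-b^\theta)\ge1-\theta y(1-b)\ge\bigl(1-y(1-b)\bigr)^\theta,
\]
by $b^\theta\ge b$ and Bernoulli's inequality. For more elements, fix the status of the last one and apply induction to the others. The conditional mean of $g(R(y))$ is nonincreasing in that status, so the one-element case gives~\eqref{eq:power}. Taking $g=\ind_\D$, $y=tx$ and $\theta=s/t$ yields $G(s)\ge G(t)^{s/t}$.

The second inequality is trivial if $G(s)=1$. If $G(s)=0$, it holds because $\bar\tau\le s$. Otherwise write $G(s)=e^{-a}$ with $a>0$. The first inequality gives $G(t)\le e^{-at/s}$ for $t\ge s$. Since $a\ge1-e^{-a}$,
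\[
\bar\tau\le s+\frac{se^{-a}}{a}\le s+\frac{se^{-a}}{1-e^{-a}}=\frac{s}{1-G(s)} .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:reverse}}\label{app:reverse}

Let $p=1-7t\in[1/2,1)$, and write $\|u\|_p=(\E u(R)^p)^{1/p}$. We show that for all nonnegative $u,v$,
\begin{equation}\label{eq:rev}
\E\bigl[u(R)\,v(\widetilde R)\bigr]\ge\|u\|_p\,\|v\|_p .
\end{equation}
This suffices, because $u^p\ge u$ for $u\in[0,1]$ and $1/p\le1+14t$.

\paragraph{One element.}
We may assume $\E u=\E v=1$. Write $u=1+a$ and $v=1+b$, so $a,b\ge-1$ have mean zero. The left-hand side of~\eqref{eq:rev} equals $1+t\,\E[a(R)b(R)]$. Let $\psi(z)=\min\{z^2,|z|\}$, and put $\Psi_a=\E\psi(a)$ and $\Psi_b=\E\psi(b)$. We have $\Psi_a\le\E|a|\le2$, and likewise $\Psi_b\le2$.

Pointwise, $ab\ge-\psi(a)-\psi(b)$. Indeed, by symmetry we only need to consider $a<0<b$. Then $|a|b\le(a^2+b^2)/2$ settles the case $b\le1$, and $|a|b\le b$ settles the case $b>1$. Since $t(\Psi_a+\Psi_b)\le1/2$,
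\begin{equation}\label{eq:left}
1+t\,\E[ab]\ge1-t(\Psi_a+\Psi_b)\ge e^{-2t(\Psi_a+\Psi_b)} .
\end{equation}

For $z\ge-1$, Taylor's formula gives
\[
1+pz-(1+z)^p=p(1-p)\int_0^z(z-s)(1+s)^{p-2}\,ds .
\]
The integral is at least $z^2/2$ for $z\le0$, and at least $z-\ln(1+z)$ for $z\ge0$. For $z>0$, the function $z-\ln(1+z)$ decreases when divided by $z^2$ and increases when divided by $z$, so it is at least $(1-\ln2)\,\psi(z)$. The integral is therefore always at least $0.3\,\psi(z)$. It follows that $\E u^p\le1-0.3\,p(1-p)\Psi_a$, and hence
\[
\|u\|_p\le e^{-0.3(1-p)\Psi_a}\le e^{-2t\Psi_a}.
\]
The same bound holds for $v$. Together with~\eqref{eq:left}, this proves~\eqref{eq:rev} for one element.

\paragraph{Induction.}
The pairs $(\ind[j\in R],\ind[j\in\widetilde R])$ are independent over $j$. Condition on the last pair being $(z,\tilde z)$. By induction, the conditional expectation of $u(R)v(\widetilde R)$ is at least $\hat u(z)\hat v(\tilde z)$, where $\hat u(z)=\|u(\cdot,z)\|_p$ and $\hat v(\tilde z)=\|v(\cdot,\tilde z)\|_p$. By the one-element case, the expectation of this product is at least $\|\hat u\|_p\|\hat v\|_p=\|u\|_p\|v\|_p$. \qed

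\end{document}
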